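# Fluctuation-induced first-order transition in the linear sigma model with cubic anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $N$-component $\Phi^4$ model with a cubic anisotropy that favours the coordinate axes. Landau theory assigns it a continuous transition, while renormalization group arguments from the 1970s predict that fluctuations make the transition discontinuous. We prove the second prediction for large finite $N$. For every coupling constant and every stable anisotropy, however weak, the model on $\mathbb Z^d$, $d=2,3,4$, has a point with latent heat, at which a symmetric state coexists with $2N$ magnetized states. The same holds for the renormalized theory in three dimensions as the cutoff is removed. The proof carries the uniform in $N$ method of Shen, Zhu and Zhu over to the free energy and combines it with reflection positivity.

## 1. Introduction

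This paper applies the large $N$ method of Shen, Zhu and Zhu [SZZ22] to a question about the order of a phase transition. The model is formally given by

$$
d\nu(\Phi)\propto\exp\Big(-\int \tfrac12|\nabla\Phi|^2+\tfrac m2|\Phi|^2+\frac{\lambda}{4N}\Big[\Big(\sum_{i=1}^N\Phi_i^2\Big)^2-\kappa\sum_{i=1}^N\Phi_i^4\Big]dx\Big)\mathcal D\Phi ,\tag{1.1}
$$

with $\lambda>0$ and $0<\kappa<1$. At $\kappa=0$ it reduces to the $O(N)$ linear sigma model. For $0<\kappa<1$ the quartic term is still positive definite, and the symmetry group consists of the signed permutations of the components. The minimizers of the potential leave the origin continuously as $m$ becomes negative. Landau theory therefore gives a continuous transition.

Physicists have long expected fluctuations to overturn this conclusion. The mechanism was found for gauge theories by Coleman and Weinberg [CW73] and by Halperin, Lubensky and Ma [HLM74]. The model (1.1) is its standard scalar example [Aha73, Wal73, Rud78, ASYZ97]: the renormalization group flow runs away from the $O(N)$ fixed point, and this is interpreted as a first-order transition. These arguments rest on formal expansions and simulations. We know of no earlier proof, either on the lattice or in the continuum.

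### 1.1. Main results

Let $\Lambda=(\varepsilon\mathbb Z/L\mathbb Z)^d$, where $L$ and $1/\varepsilon$ are powers of two. Let $G$ be the kernel of $(1-\Delta)^{-1}$ with respect to $\varepsilon^d\sum_x$, and put $a=G(0)$ and $b=\varepsilon^d\sum_xG(x)^3$. We use the variable $\psi=\Phi/\sqrt N$ and set

$$
V(\psi)=\frac\lambda4\Big(|\psi|^4-\kappa\sum_i\psi_i^4\Big),\qquad 
\nu_{\Lambda,r}(d\psi)\propto\exp\Big(-N\varepsilon^d\sum_x\big[\tfrac12|\nabla\psi|^2+\tfrac m2|\psi|^2+V(\psi)\big]\Big)d\psi .
$$

The bare mass carries the two usual counterterms:

$$
m=r-\frac{\lambda(N+2-3\kappa)}N\,a+\hat\gamma\, b,\qquad \hat\gamma=\frac{2\lambda^2(N+2-6\kappa+3\kappa^2)}{N^2}.
$$

Up to a constant independent of $r$, the free energy $\mathfrak f_\Lambda(r)$ is $-(NL^d)^{-1}$ times the logarithm of the partition function, minus $ra/2$. It is concave in $r$. We let $L\to\infty$ in one of two regimes.

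* **(L)** $\varepsilon=1$, $d\ge2$, $E(k)=\sum_j4\sin^2(k_j/2)$ on $[-\pi,\pi]^d$, and $\kappa_d<\kappa<1$, where
$$\kappa_d=\Big(1+\lambda\int E(k)^{-2}\tfrac{dk}{(2\pi)^d}\Big)^{-1}.$$
Thus $\kappa_d=0$ for $d=2,3,4$. In this regime $a$ and $b$ converge, and $r$ is just a shifted bare mass.
* **(C)** $d=3$, $\varepsilon\to0$, $E(k)=|k|^2$ on $\mathbb R^3$, and $0<\kappa<1$. Here we set $\kappa_d=0$.

The constants $r_*\in\mathbb R$, $v>0$ and $Q>0$ in the theorems depend only on the regime and on $d,\lambda,\kappa$. They are defined in Section 1.3.

**Theorem 1.1 (Latent heat).** *For every $\delta\in(0,v/4)$ there is $N_0$ such that the following holds for all $N\ge N_0$. Every sequence of tori in regime (L) or (C) has a subsequence along which $\mathfrak f_\Lambda-\mathfrak f_\Lambda(r_*)$ converges near $r_*$ to a concave function $\mathfrak f$. There is $r_N$ with $|r_N-r_*|\le\delta$ and*
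$$\mathfrak f'(r_N-)-\mathfrak f'(r_N+)\ge Q-\delta .$$

Let $\mathcal M=\{0,\pm ve_1,\dots,\pm ve_N\}\subset\mathbb R^N$.

**Theorem 1.2 (Coexistence).** *In Theorem 1.1 one can also choose $r_\Lambda\to r_N$ so that $\nu_{\Lambda,r_\Lambda}$ converges weakly to a translation invariant measure $\nu$. The spatial average $M\in\mathbb R^N$ of the field exists in $L^2(\nu)$, and*
$$
\nu(|M|_\infty\le\delta)\ge\tfrac12-\delta,\qquad \nu(|M\mp ve_i|_\infty\le\delta)\ge\frac{1/2-\delta}{2N}\quad(1\le i\le N).
$$
*Conditioning on these events gives $2N+1$ mutually singular translation invariant measures. The first is invariant under all signed permutations, and the others are magnetized. In regime (L) all of them are Gibbs measures for the same parameters.*

We now compare with earlier rigorous work. On the lattice, temperature-driven first-order transitions are known for models with many discrete states [KS82] and for sharply peaked nonlinear interactions [vES02]. They are also known in high dimension when mean-field theory predicts them, which covers a discrete cubic model [BC03]. None of these results reaches a weak anisotropy.

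In the continuum, phase coexistence for scalar fields has been derived from degenerate minima of the classical potential [GJS75, FSS76, Imb81, CGW22]. The classical potential of (1.1) never has a minimum at the origin together with minima elsewhere. The large $N$ results of [SSZZ22, SZZ22, DS26] concern the isotropic model and its convergence to a single Gaussian field.

### 1.2. Methodology and difficulties

We take the following idea from [SZZ22]. One writes the field as a Gaussian part, an explicit cubic correction and a remainder. The remainder is estimated only after summing over components, with coercivity supplied by the square of $\sum_i\Phi_i^2$. Averages over components are then centred: their fluctuations gain a power of $1/N$, and their means act as a mass.

In [SZZ22] the parameters are chosen so that this mass is harmless. Here it depends on the local magnetization, and this feedback causes the transition. Three new difficulties arise.

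First, we must compare the weights of competing phases. We therefore run the estimate on the Boué–Dupuis formula instead of the Langevin dynamics. The treatment of the small scales follows Barashkov and Gubinelli [BG20], with constants now independent of $N$.

Second, the induced mass is random and varies in space. We define it from a rounded local magnetization, which takes only polynomially many values in $N$ per block. Conditioning on it costs nothing at leading order. The Golden–Thompson inequality then bounds the resulting determinant by a local potential.

Third, the anisotropy has the wrong sign and is as large as the coercive term. Large fields are handled by the part of the square that remains after linearization.

The passage from free energies to coexistence follows the scheme of [KS82]. Chessboard estimates were combined with the variational method for scalar $\Phi^4_3$ in [CGW22].

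### 1.3. Background and heuristics

Suppose that one component condenses, with $\psi_1^2=y$, and that the others are Gaussian with squared mass $\sigma$. Integrating them out produces

$$
f(\sigma)=\frac12\int\Big[\log\Big(1+\frac{\sigma-1}{1+E(k)}\Big)-\frac{\sigma-1}{1+E(k)}\Big]\frac{dk}{(2\pi)^d}.
$$

Put $H(\sigma)=\sigma-2\lambda f'(\sigma)$. Its derivative $1+\lambda\int(\sigma+E)^{-2}\frac{dk}{(2\pi)^d}$ decreases strictly from $1/\kappa_d$ to $1$. For $r>r_0:=H(0+)$ and $y\ge0$, the self-consistent mass is $\sigma_r(y)=H^{-1}(r+\lambda y)$. With $\sigma=\sigma_r(y)$, the formal $N=\infty$ potential is

$$
W_r(y)=f(\sigma)+\frac{\sigma y}2-\frac{(\sigma-r)^2}{4\lambda}-\frac{\lambda\kappa}4y^2 .
$$

The right-hand side is stationary in $\sigma$, so

$$
\partial_yW_r=\tfrac12(\sigma-\lambda\kappa y),\qquad \partial_rW_r=\frac{\sigma-r}{2\lambda}.\tag{1.2}
$$

For $d\le4$ the infrared divergence of $H'$ makes $\sigma_r$ very flat near criticality, so any $\kappa>0$ destroys the convexity of $W_r$. For $d\ge5$ and $\kappa\le\kappa_d$, the function $W_r$ is convex. This is the sense in which the transition is caused by long-wavelength fluctuations.

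For $s\in\mathbb R^N$ put
$$\mathcal W_r(s)=W_r(|s|^2)+\tfrac{\lambda\kappa}4\big(|s|^4-|s|_4^4\big).$$
The next lemma is proved in Appendix B. Its constants do not depend on $N$.

**Lemma 1.3.** *There are $r_*$, $v>0$ and a compact interval $I\subset(r_0,\infty)$ centred at $r_*$ with the following properties. Write $W^0(r)=W_r(0)$ and $W^1(r)=\min_{y\ge v^2/4}W_r(y)$.*

1. *On $I$ we have $\min W_r=\min(W^0,W^1)$ and $|W^1-W^0|\le1$. The difference $W^1-W^0$ is strictly increasing and vanishes at $r_*$. Both functions are Lipschitz on $I$ and differentiable at $r_*$, and $Q:=(W^1-W^0)'(r_*)>0$.*
2. *For $r\in I$, $\mathcal W_r(s)\ge W^0(r)$ if $|s|_\infty\le v/2$, and $\mathcal W_r(s)\ge W^1(r)$ if $|s|_\infty\ge v/2$.*
3. *For each $\delta_0>0$ there is $c_0\in(0,1]$ such that $\mathcal W_r(s)\ge\min W_r+c_0$ whenever $|r-r_*|\le c_0$ and $\operatorname{dist}_\infty(s,\mathcal M)\ge\delta_0/2$.*

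### 1.4. Future directions

Our threshold $N_0$ depends on $\lambda$ and $\kappa$. The renormalization group predicts more, namely a first-order transition for each fixed $N\ge3$ and all $\kappa\in(0,1)$ in $d=3$. We do not prove this. Nor do we prove clustering of the symmetric state, or uniqueness and rotation invariance of the continuum limit.

### 1.5. Structure of the paper

Section 2 introduces the stochastic terms and derives an exact identity for the variational functional. Section 3 proves two-sided bounds on the free energy. Section 4 deduces both theorems. Appendix A contains the estimates on Fourier multipliers, and Appendix B proves Lemma 1.3.

### 1.6. Some notations

Constants $C$, $c$ and those implicit in $\lesssim$ are independent of $N$, $\Lambda$ and $r\in I$. On $\mathbb R^N$, $|\cdot|$ is the Euclidean norm and $|\cdot|_p$ is the $\ell^p$ norm.

We write $\operatorname{av}$ for the average over $\Lambda$ and $\tau_h$ for translation by $h$. For random fields,
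$$\langle F\rangle=\mathbf E\operatorname{av}F,\qquad \langle F,F'\rangle=\langle F\cdot F'\rangle,\qquad \|F\|_p=\langle|F|^p\rangle^{1/p}.$$
All these quantities include the expectation. We put $\omega=(1-\Delta)^{1/2}$ and $\|F\|_{H^\alpha}=\|\omega^\alpha F\|_2$.

On $N\times N$ matrices we use the Hilbert norm
$$|B|^2=\inf_{\alpha\in\mathbb R}\big(\alpha^2+\|B-\alpha\,\mathrm{Id}\|_{HS}^2\big).$$
It satisfies $|B|_{op}\lesssim|B|$ and $|BB'|\lesssim|B||B'|$.

We tile $\Lambda$ by cubes $\square$ of dyadic side $\ell\le1$, called blocks. In regime (L), $\ell=1$. We write $\psi_\square$ for the block average, also regarded as a field that is constant on blocks.

## 2. Stochastic terms and decomposition of the free energy

### 2.1. Renormalization

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\sqrt{-\chi'}$ smooth. Define

$$
G_t=\chi(\omega/t)\,\omega^{-2},\qquad J_t=(\partial_tG_t)^{1/2},\qquad\theta_t=\chi(2\omega/t).
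$$

The multiplier $J_t$ is supported in $t\le\omega\le2t$. Hence

$$
\theta_tJ_s=\dot\theta_tJ_s=0\ \ (s\ge t),\qquad(1-\theta_t)J_s=\dot\theta_tJ_s=0\ \ (s\le t/4).\tag{2.1}
$$

All these multipliers are constant for $t\ge2\max\omega$, so time integrals run over a bounded interval. For processes, omitting the time index means taking the final value.

Let $\xi$ be a cylindrical Brownian motion on $L^2(\Lambda;\mathbb R^N)$ and let $Z_t=N^{-1/2}\int_0^tJ_s\,d\xi_s$. Put

$$
c_t=G_t(0),\qquad V_t=\exp\Big(-\frac{c_t}{2N}\Delta_{\mathbb R^N}\Big)V,\qquad\gamma_t=\hat\gamma\,\varepsilon^d\sum_xG_t(x)^3 .
$$

Then $\nu_{\Lambda,r}$ has density proportional to $e^{-NL^dF_r}$ with respect to the law of $Z$, where

$$
F_r(\psi)=\operatorname{av}\big[V_\infty(\psi)+\tfrac12\gamma|\psi|^2+\tfrac12(r-1)(|\psi|^2-a)\big].
$$

We normalize $\mathfrak f_\Lambda(r)=-(NL^d)^{-1}\log\mathbf Ee^{-NL^dF_r(Z)}$.

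The Boué–Dupuis formula [BD98, Üst14] states that, for measurable $F$ which is bounded below and of polynomial growth,

$$
-\frac1{NL^d}\log\mathbf Ee^{-NL^dF(Z)}=\inf_u\Big\{\mathbf EF(Z+U)+\frac12\int\|u_t\|_2^2\,dt\Big\},\qquad U_t=\int_0^tJ_su_s\,ds.\tag{2.2}
$$

The infimum is over progressively measurable controls. Write $\mathcal C_r(u)$ for the expression in braces when $F=F_r$. We only consider controls of finite cost. Since $V\gtrsim|\psi|^4$, they satisfy $\|U\|_4<\infty$.

Let $\mathbf V(x,y)$ be the matrix $\big(\sum_{k,l}\partial_{ijkl}V\,x_ky_l\big)_{ij}$, that is,
$$\mathbf V(x,y)=2\lambda\big((x\cdot y)\mathrm{Id}+xy^T+yx^T\big)-6\lambda\kappa\operatorname{diag}(x_iy_i).$$
Then $|\mathbf V(x,y)|\lesssim|x||y|$.

The processes $A_t=\nabla V_t(Z_t)$ and $B_t=\nabla^2V_t(Z_t)$ are martingales. With $q_t=|Z_t|^2-c_t$,

$$
\begin{aligned}
A_{t,i}&=\lambda\Big(q_t-\frac{(2-3\kappa)c_t}N\Big)Z_{t,i}-\lambda\kappa Z_{t,i}^3,\\
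B_t&=2\lambda Z_tZ_t^T+\lambda\Big(q_t-\frac{(2-3\kappa)c_t}N\Big)\mathrm{Id}-3\lambda\kappa\operatorname{diag}(Z_{t,i}^2).
\end{aligned}
$$

Finally we set

$$
t_0=N^{1/16},\qquad X_t=-\int_{t_0}^{t\vee t_0}J_s^2A_s\,ds .
$$

In regime (L) we take $N$ so large that $t_0\ge2\max\omega$. Then $X=0$, $\theta_{t_0}=1$, and every integral over $t>t_0$ vanishes.

### 2.2. Uniform in $N$ estimates for stochastic terms

**Lemma 2.1.** *For $t\ge1$ and $p<\infty$ we have $\|Z_t\|_p\lesssim t^{1/2}$ and $\|B_t\|_p\lesssim t$. Moreover,*

$$
\|q_t\|_p+\big\||B_t-2\lambda Z_tZ_t^T|_{op}\big\|_p\lesssim\frac t{\sqrt N},\qquad\big\||Z_t|_4\big\|_p\lesssim\frac{t^{1/2}}{N^{1/4}},\qquad\|A_t\|_p\lesssim\frac{t^{3/2}}{\sqrt N}.
$$

*The mean of $B_t(0)B_t(h)$ is $3\hat\gamma G_t(h)^2\mathrm{Id}$. The first chaos component of $B_t(0)A_t(h)$ is $3\hat\gamma G_t(h)^2Z_t(h)$.*

*Proof.* The components of $Z_t(x)$ are independent Gaussians of variance $c_t/N\lesssim t/N$. The variable $q_t$ is a sum of $N$ independent centred terms of size $t/N$, which gives its bound. The remaining bounds follow from the explicit formulas and Minkowski's inequality.

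For the last two claims, write $B_t=\frac12{:}\mathbf V(Z_t,Z_t){:}$ and $A_t=\frac16{:}\mathbf V(Z_t,Z_t)Z_t{:}$. There are $2$ and $6$ double contractions, respectively. Both computations therefore produce the matrix $\frac12N^{-2}G_t(h)^2\,\Gamma$, where
$$\Gamma_{ij}=\sum_{k,l,n}\partial_{ikln}V\,\partial_{jkln}V=12\lambda^2(N+2-6\kappa+3\kappa^2)\,\delta_{ij}.\qquad\square$$

The rest of this subsection concerns regime (C). By (A.1), $J_t^2=\sum_hw_t(h)\tau_h$ with $\sum_h|w_t(h)|(1+t|h|)\lesssim t^{-3}$. Hence

$$
\dot\gamma_t=3\hat\gamma\sum_hw_t(h)G_t(h)^2,\qquad|\dot\gamma_t|\lesssim\frac1{Nt},\qquad|\gamma_t|\lesssim\frac{\log(2+t)}N.\tag{2.3}
$$

Lemma 2.1 and (2.1) give

$$
\|X\|_p\lesssim(Nt_0)^{-1/2},\qquad\|X\|_{H^{1/4}}\lesssim1,\qquad\|(1-\theta_t)X_t\|_p+t\|\dot\theta_tX\|_p\lesssim t^{-1/2}.\tag{2.4}
$$

For $t\ge t_0$ define

$$
\begin{aligned}
\Xi^1_t&=\mathbf V(Z_t,\dot\theta_tX),&\Xi^2_t&=B_tJ_t^2B_t-\dot\gamma_t\mathrm{Id},\\
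\Xi^3_t&=B_t^2-\mathbf EB_t^2,&\Xi^4_t&=B_tJ_t^2A_t-3\hat\gamma\sum_hw_t(h)G_t(h)^2\tau_hZ_t .
\end{aligned}
$$

Assign to them the sizes $S_1=S_2=t^{-1}$, $S_3=t^2$ and $S_4=t^{-1/2}$.

**Lemma 2.2.** *We have $\|\Xi^j_t\|_4\lesssim S_j$ and $\|\Xi^j_t\|_{H^{-1}}\lesssim S_jt^{-3/4}$. For $j\le3$ and any random vector field $F$,*

$$
|\langle F,\Xi^j_tF\rangle|\lesssim S_j\,t^{-1/8}\,\|F\|_4\big(\|F\|_4+\|F\|_{H^{1/4}}\big).\tag{2.5}
$$

*Proof.* The $L^4$ bounds follow from Lemma 2.1 and (2.4).

Each $\Xi^j_t(x)$ is the part in chaoses of order at least two of a weighted sum of products of Wick monomials. These products are multilinear of degree $n\in\{4,5\}$ in variables $Z_s(x+h)$ with $s\le t$. The multilinear maps are bounded uniformly in $N$, and the total weight is $O(S_jt^{-n/2})$. For $j=1$ we use (2.1) here, and the mean vanishes because $X$ lies in the third chaos.

Let $R(z)$ be the expected inner product of $\Xi^j_t(0)$ and $\Xi^j_t(z)$, and expand it by Wick's theorem. Every line carries a factor $N^{-1}G_s$ and a sum over one index in $\{1,\dots,N\}$. So all powers of $N$ cancel. At least two lines join the two copies. We bound these two in $L^4$ and the others in $L^\infty$, using (A.2). This gives
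$$\Big(\varepsilon^3\sum_zR(z)^2\Big)^{1/2}\lesssim S_j^2\,t^{-n}\,t^{n-2}\,t^{1/2}=S_j^2t^{-3/2}.$$
Since $\|\Xi^j_t\|_{H^{-1}}^2=\varepsilon^3\sum_zG(z)R(z)$, the second bound follows from Cauchy–Schwarz and (A.2).

For (2.5), put $s=4t^{1/2}$ and write $\theta_s=\sum_hw(h)\tau_h$, so that $\sum_hw(h)=1$. The low frequencies satisfy $\|\theta_s\Xi^j_t\|_2\le s\|\Xi^j_t\|_{H^{-1}}\lesssim S_jt^{-1/4}$, and we pair them with $\|F\|_4^2$. The high frequencies contribute
$$\sum_hw(h)\big(\langle F,\Xi^j_tF\rangle-\langle\tau_{-h}F,\Xi^j_t\,\tau_{-h}F\rangle\big).$$
By (A.1) and (A.3), this is $O(S_js^{-1/4}\|F\|_4\|F\|_{H^{1/4}})$. $\square$

### 2.3. Decomposition

Given a control $u$, put $U^\flat_t=\theta_tU$. By (2.1), both $U^\flat_t$ and $\dot U^\flat_t$ are adapted. Following [BG20], define

$$
\hat u_t=u_t+\mathbf 1_{t>t_0}J_t(A_t+B_tU^\flat_t),\qquad\mathcal L=\int\|\hat u_t\|_2^2\,dt,\qquad\mathcal N=1+\|U\|_4^4+\mathcal L<\infty .
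$$

Then $U_t=X_t+K_t$, where

$$
K_t=\int_0^tJ_s\hat u_s\,ds-\int_{t_0}^{t\vee t_0}J_s^2(B_sU^\flat_s)\,ds.\tag{2.6}
$$

The large scales are described by

$$
\mathsf Z=Z_{t_0},\quad\mathsf Y=U_{t_0},\quad P=\mathsf Z\cdot U^\flat_{t_0},\quad\rho=2P+|U|^2,\quad\tilde\rho=|\mathsf Z+\mathsf Y|^2-c_{t_0}.
$$

**Lemma 2.3 (Energy balance).** *There is $\mathfrak c_1$, independent of $u$ and $r$, such that*

$$
\mathcal C_r(u)=\mathfrak c_1+\langle V(U)\rangle+\frac{r-1}2\langle\rho\rangle+\frac12\mathcal L+\Theta+\int_{t_0}^\infty(E_1+\dots+E_5)\,dt .
$$

*Here, with $A$, $B$, $U^\flat$ evaluated at time $t_0$,*

$$
\Theta=\langle A,\mathsf Y\rangle+\langle BU^\flat,\mathsf Y-U^\flat\rangle+\tfrac12\langle U^\flat,BU^\flat\rangle+\langle\mathsf Z,\nabla V(U^\flat)\rangle+\gamma_{t_0}\langle\mathsf Z+\tfrac12U^\flat,U^\flat\rangle ,
$$

*and*

$$
\begin{aligned}
E_1&=\langle B_t\dot U^\flat_t,U_t-U^\flat_t\rangle,&E_2&=\langle Z_t,\nabla^2V(U^\flat_t)\dot U^\flat_t\rangle,\\
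E_3&=\tfrac12\dot\gamma_t\|U^\flat_t\|_2^2-\tfrac12\|J_t(B_tU^\flat_t)\|_2^2,&E_4&=\langle\dot\gamma_tZ_t-B_tJ_t^2A_t,U^\flat_t\rangle,\\
E_5&=\langle(\gamma_t+r-1)Z_t+\gamma_tU^\flat_t,\dot U^\flat_t\rangle .
\end{aligned}
$$

*Proof.* Taylor's formula gives
$$V_\infty(Z+U)=V_\infty(Z)+A\cdot U+\tfrac12U\cdot BU+Z\cdot\nabla V(U)+V(U).$$
Keep the final values $A$, $B$, $Z$ fixed. Apply the fundamental theorem of calculus on $[t_0,\infty)$ to

$$
A\cdot U_t,\quad U^\flat_t\cdot BU_t-\tfrac12U^\flat_t\cdot BU^\flat_t,\quad Z\cdot\nabla V(U^\flat_t),\quad\gamma_t(Z+\tfrac12U^\flat_t)\cdot U^\flat_t,\quad(r-1)Z\cdot U^\flat_t .
$$

In each resulting term the other factors are adapted. Under the expectation we may therefore replace $A,B,Z$ by $A_t,B_t,Z_t$. All products are integrable, because $U^\flat_t,\dot U^\flat_t\in L^4$ and $u,U_t\in L^2$.

The terms containing $u_t$ explicitly add up to $\langle J_t(A_t+B_tU^\flat_t),u_t\rangle$. Together with $\frac12\|u_t\|_2^2$ they equal
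$$\tfrac12\|\hat u_t\|_2^2-\tfrac12\|J_t(A_t+B_tU^\flat_t)\|_2^2 .$$
Expand the last square and absorb $\|J_tA_t\|_2^2$ into $\mathfrak c_1$. $\square$

## 3. Uniform in $N$ estimates

For a Borel set $D\subset\mathbb R^N$ and $\zeta\in[0,1]$, let $\mathcal A_{D,\zeta}$ be the event that $\psi_\square\in D$ for at least a fraction $1-\zeta$ of the blocks. For an event $\mathcal A$ put
$$\mathfrak f_\Lambda(r|\mathcal A)=\mathfrak f_\Lambda(r)-(NL^d)^{-1}\log\nu_{\Lambda,r}(\mathcal A).$$
This is the free energy restricted to $\mathcal A$, and it is concave in $r$.

**Theorem 3.1.** *For every $\vartheta>0$ there is a block size $\ell$ with the following property. If $N$ and $L$ are large, and in regime (C) $\varepsilon$ is small, there is $\mathfrak c=\mathfrak c(N,\Lambda)$ such that for all $r\in I$, $D$ and $\zeta$,*

$$
\mathfrak f_\Lambda(r)\le\mathfrak c+\min W_r+\vartheta,\tag{3.1}
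$$

$$
\mathfrak f_\Lambda(r|\mathcal A_{D,\zeta})\ge\mathfrak c+\min\Big\{\inf_{\operatorname{dist}_\infty(s,D)\le\vartheta}\mathcal W_r(s),\ \min W_r+1\Big\}-\vartheta-\zeta,\tag{3.2}
$$

$$
\nu_{\Lambda,r}\big[|\psi_\square|^2\big]\le C(\ell).\tag{3.3}
$$

The proof rests on the next proposition. Put

$$
\mathcal E_r(u)=\frac\lambda4\|\rho\|_2^2+\frac{r-1}2\langle\rho\rangle-\frac{\lambda\kappa}4\big\langle|U|_4^4\big\rangle+\frac12\mathcal L,\qquad g_R(x)=|x|^2\big(1-\chi(|x|^2/R)\big).
$$

**Proposition 3.2.** *There are $\mathfrak c$, independent of $u$ and $r$, and a sequence $e_N\to0$, independent of $u$, $r$ and $\Lambda$, such that*

$$
|\mathcal C_r(u)-\mathfrak c-\mathcal E_r(u)|\le e_N\mathcal N,\tag{3.4}
$$

$$
|\langle P,g_R(U)\rangle|\le(CR^{-1/20}+e_N)\mathcal N\qquad(R\ge1),\tag{3.5}
$$

$$
\|U-\mathsf Y\|_2+\|\rho-\tilde\rho\|_1\le e_N\mathcal N.\tag{3.6}
$$

*Moreover, $\|U-U_\square\|_2\lesssim\ell^{1/4}\mathcal N^{1/2}$ in regime (C), and $U=U_\square$ in regime (L).*

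### 3.1. Uniform estimates based on Proposition 3.2

**Lemma 3.3 (Coercivity).** *For large $N$, $\mathcal C_r(u)\ge\mathfrak c+c\,\mathcal N-C$.*

*Proof.* With $g=g_R(U)$ we have
$$\rho^2\ge2\rho g-g^2=4Pg+(2|U|^2-g)g\ge4Pg+|U|^4-4R^2 .$$
Also $|\frac{r-1}2\rho|\le\frac{\lambda(1-\kappa)}8\rho^2+C$ and $|U|_4\le|U|$. Hence (3.5) gives

$$
\mathcal E_r(u)\ge\frac{\lambda(1-\kappa)}8\|U\|_4^4+\frac12\mathcal L-C(R^{-1/20}+e_N)\mathcal N-CR^2 .
$$

Fix $R$ large and apply (3.4). $\square$

Write $\hat G(k)\in[0,1]$ for the symbol of $G_{t_0}$, and define

$$
f_\Lambda(\sigma)=\frac1{2L^d}\sum_k\big[\log(1+(\sigma-1)\hat G(k))-(\sigma-1)\hat G(k)\big].
$$

The summand and its derivative in $\sigma$ are $O(\omega^{-4})$, locally uniformly in $\sigma>0$. Hence $f_\Lambda\to f$ in $C^1_{loc}(0,\infty)$ as $N,L\to\infty$, with $\varepsilon\to0$ in regime (C).

**Lemma 3.4.** *For deterministic fields $\sigma:\Lambda\to(0,\infty)$ and $s:\Lambda\to\mathbb R^N$, put*
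$$\mathcal G_{\sigma,s}(z)=\operatorname{av}\big[\tfrac12(\sigma-1)(|z|^2-c_{t_0})-\sigma s\cdot z+\tfrac12\sigma|s|^2-f_\Lambda(\sigma)\big].$$
*Then $\mathbf E\exp(-NL^d\mathcal G_{\sigma,s}(\mathsf Z))\le1$.*

*Proof.* By continuity we may assume $\hat G>0$. Put $T=\hat G^{-1}-1\ge0$ and perform the Gaussian integral.

The source contributes $\frac N2\varepsilon^d\sum_x\sigma s\cdot(T+\sigma)^{-1}(\sigma s)$, which is at most $\frac N2\varepsilon^d\sum_x\sigma|s|^2$.

For the determinant, insert the Golden–Thompson inequality $\operatorname{Tr}e^{-t(T+\sigma)}\le\operatorname{Tr}e^{-tT}e^{-t\sigma}$ into $\log x=\int_0^\infty(e^{-t}-e^{-tx})\,dt/t$. This gives

$$
\operatorname{Tr}\log(T+\sigma)\ge\varepsilon^d\sum_xL^{-d}\sum_k\log(T(k)+\sigma(x)).
$$

Add $\operatorname{Tr}\log\hat G$ and subtract the Wick term. The right-hand side becomes $2\varepsilon^d\sum_xf_\Lambda(\sigma(x))$. $\square$

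*Proof of (3.2).* We have
$$\mathbf 1_{\mathcal A_{D,\zeta}}\le\exp\big(-NL^d(\operatorname{av}\mathbf 1_{D^c}(\psi_\square)-\zeta)\big).$$
By (2.2), it suffices to bound $\mathcal C_r(u)+\langle\mathbf 1_{D^c}((Z+U)_\square)\rangle$ from below. We may assume $\mathcal C_r(u)\le\mathfrak c+\min W_r+1$. Then $\mathcal N\lesssim1$ by Lemma 3.3.

**Step 1 (The local mass).** Fix a large $R_0$, a large integer $n$ and a small mesh $\eta>0$. Put $R_1=4^nR_0$. By the pigeonhole principle, some $R\in\{4^jR_0:0\le j<n\}$ satisfies

$$
\big\langle|U|^4\mathbf 1_{R<|U|^2\le4R}\big\rangle\lesssim1/n.\tag{3.7}
$$

Define a random field $s$, constant on blocks, as follows. If $|U_\square|^2\le2R$, round each coordinate of $U_\square$ towards zero to a multiple of $\eta$. Otherwise put $s=0$. Then
$$s\cdot U_\square\ge|s|^2,\qquad |s|_1\le 2R/\eta .$$
In particular $s$ takes at most $(2N+1)^{2R/\eta^2}$ values on each block.

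Let $\sigma=\sigma_r(|s|^2)$ and $\bar\rho=(\sigma-r)/\lambda$, so that $|\bar\rho|\lesssim1+|s|^2$. We use the identity

$$
\frac\lambda4\rho^2+\frac{r-1}2\rho=\frac{\sigma-1}2\rho-\frac{(\sigma-r)^2}{4\lambda}+\frac\lambda4(\rho-\bar\rho)^2.\tag{3.8}
$$

Below, $o(1)$ refers to the limit in $N$ and $\Lambda$ with $R_1,\eta,\ell$ fixed. It is uniform in $u$ and $r$.

**Step 2 (The linear term).** Let $\mathcal J$ be the finite set of possible fields $s$. Let $\mathcal G$ be the minimum over $\mathcal J$ of $\mathcal G_{\sigma_r(|s|^2),s}$. By Lemma 3.4, $\mathbf Ee^{-NL^d\mathcal G(\mathsf Z)}\le|\mathcal J|$.

The law of $\mathsf Z+\mathsf Y$ has relative entropy at most $\frac12NL^d\int_0^{t_0}\|u_t\|_2^2\,dt$ with respect to the law of $\mathsf Z$ [Leh13, Proposition 1]. The entropy inequality therefore gives

$$
\mathbf E\,\mathcal G(\mathsf Z+\mathsf Y)+\frac12\mathcal L\ge-\frac{\log|\mathcal J|}{NL^d}\ge-\frac{2R\log(2N+1)}{\eta^2\ell^dN}.
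$$

Since $\mathcal G$ is a minimum, the same bound holds with $\mathcal G_{\sigma,s}$ for our random $s$ in place of $\mathcal G$.

Next, $|s\cdot\mathsf Z|\le|s|_1|\mathsf Z|_4$. Lemma 2.1 and (3.6) thus give
$$\langle\sigma s,\mathsf Z+\mathsf Y\rangle=\langle\sigma s,U_\square\rangle+o(1)\ge\langle\sigma|s|^2\rangle+o(1).$$
Using (3.6) once more to replace $\tilde\rho$ by $\rho$, we obtain

$$
\tfrac12\langle(\sigma-1)\rho\rangle+\tfrac12\mathcal L\ge\big\langle f(\sigma)+\tfrac12\sigma|s|^2\big\rangle-o(1).\tag{3.9}
$$

**Step 3 (The remaining square).** Put $g=g_R(U)$ and $\mathsf d=|U-U_\square|$. We claim that, pointwise,

$$
\begin{aligned}
(\rho-\bar\rho)^2-\kappa|U|_4^4+\kappa|s|_4^4\ge{}&4Pg-C|U|^4\big(\mathbf 1_{R<|U|^2\le4R}+R^{-1}\big)\\
&-C(R_1)(\eta+\mathsf d+\mathsf d^2).
\end{aligned}\tag{3.10}
$$

Start from $(\rho-\bar\rho)^2\ge4Pg+(2|U|^2-g)g-2\bar\rho g$ and distinguish three cases.

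* If $|U|^2\le R$, then $g=0$. When $|U_\square|^2\le2R$, we have $|U|_4^4-|s|_4^4\lesssim R^{3/2}(\mathsf d+\eta)$. Otherwise $\mathsf d\gtrsim1$ and $|U|_4^4\le R^2$.
* If $R<|U|^2\le4R$, then $|\bar\rho|g+|U|_4^4\lesssim|U|^4$.
* If $|U|^2>4R$, then $(2|U|^2-g)g=|U|^4\ge\kappa|U|_4^4$. When $|U_\square|^2>2R$, we have $s=0$ and $|\bar\rho|g\lesssim|U|^4/R$. Otherwise $\mathsf d\gtrsim|U|$ and $|\bar\rho|g\lesssim R\,\mathsf d^2$.

This proves (3.10).

**Step 4 (Conclusion).** Combining (3.4), (3.5) and (3.7)–(3.10), we get

$$
\mathcal C_r(u)\ge\mathfrak c+\langle\mathcal W_r(s)\rangle-C\big(R_0^{-1/20}+n^{-1}\big)-C(R_1)\big(\eta+\|\mathsf d\|_2+\|\mathsf d\|_2^2\big)-o(1).
$$

The components of $Z_\square$ have variance at most $\ell^{-d}/N$, so $\||Z_\square|_4\|_4=o(1)$. If $\eta<\vartheta/2$, it follows that $|(Z+U)_\square-s|_\infty\le\vartheta$ outside a set of averaged probability $O(R_0^{-2})+o(1)$.

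Off that set, $\mathcal W_r(s)+\mathbf 1_{D^c}((Z+U)_\square)$ is at least the minimum appearing in (3.2). On that set it is at least this minimum minus one. Choose first $R_0$ and $n$, then $\eta$ and $\ell$, and finally $N$ and $\Lambda$. This gives (3.2). $\square$

*Proof of (3.1).* Let $y$ minimize $W_r$. Put $\sigma=\sigma_r(y)$, $\mu=\sigma-1>-1$ and $s=\sqrt y\,e_1$. On $[0,t_0]$ use the affine control

$$
u_t=J_ts-\mu J_t\big(1+\mu(G_{t_0}-G_t)\big)^{-1}(Z_t+U_t-G_ts).
$$

Consider the centred field $Z_t+U_t-G_ts$ in one Fourier mode, parametrized by the value $x\in[0,\hat G]$ of the symbol of $G_t$. Its variance, multiplied by $N$, solves
$$\varphi'=1-\frac{2\mu\varphi}{1+\mu(\hat G-x)},\qquad\text{so}\qquad\varphi(x)=\frac{x\,(1+\mu(\hat G-x))}{1+\mu\hat G}.$$
Summing over the modes gives

$$
\langle\tilde\rho\rangle=y+2f_\Lambda'(\sigma),\qquad\frac12\int_0^{t_0}\|u_t\|_2^2\,dt=f_\Lambda(\sigma)-\mu f_\Lambda'(\sigma)+\frac y2.\tag{3.11}
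$$

The pair $(\mathsf Z,\mathsf Y-s)$ is a stationary centred Gaussian field with i.i.d. components, and $\|\mathsf Y\|_{H^1}\lesssim1$. Consequently

$$
\|\mathsf Y\|_4\lesssim1,\quad\|(1-\theta_{t_0})\mathsf Y\|_4\lesssim t_0^{-1},\quad\|\mathsf Y_1-\sqrt y\|_4\lesssim N^{-1/2},\quad\|\tilde\rho-\langle\tilde\rho\rangle\|_2\lesssim t_0N^{-1/2}.
$$

For $t>t_0$, put $\tilde B_t=B_t\mathbf 1_{|B_t|\le t^{3/2}}$ and let $u$ solve
$$u_t=-J_t(A_t+\tilde B_t\theta_tU_t).$$
This is a linear equation with bounded coefficients on a bounded interval. It has an adapted solution with all moments finite. By (A.1) and (2.4),
$$\|U-\mathsf Y\|_4\lesssim t_0^{-1/2}(1+\|U\|_4),$$
so $\|U-\mathsf Y\|_4=o(1)$.

Also $|B_t-\tilde B_t|\le t^{-3/2}|B_t|^2$. Hence $\|\hat u_t\|_2\lesssim t^{-1}$ for $t>t_0$, and these times contribute $o(1)$ to $\mathcal L$. In particular $\mathcal N\lesssim1$.

Finally,

$$
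\rho-\tilde\rho=-q_{t_0}-2\mathsf Z\cdot(1-\theta_{t_0})\mathsf Y+|U|^2-|\mathsf Y|^2\tag{3.12}
$$

is $o(1)$ in $L^2$. By the definition of $\sigma_r$, $y+2f'(\sigma)=(\sigma-r)/\lambda$. So the square in (3.8) is $o(1)$ in $L^1$. Since $\langle|U|_4^4\rangle\ge y^2-o(1)$, (3.8) and (3.11) give $\mathcal E_r(u)\le W_r(y)+o(1)$. Now apply (3.4). $\square$

*Proof of (3.3).* Apply (2.2) to $F_r-\operatorname{av}|\psi_\square|^2$. We have
$$\|(Z+U)_\square\|_2^2\le2\ell^{-d}+2\mathcal N^{1/2}.$$
By Lemma 3.3, the tilted free energy is at least $\mathfrak c-C(\ell)$. Jensen's inequality, (3.1) and translation invariance give (3.3). $\square$

### 3.2. Proof of Proposition 3.2

**Step 1 (Regularity, regime (C)).** By Cauchy–Schwarz in each Fourier mode, the first integral in (2.6) has $H^1$ norm at most $\mathcal L^{1/2}$. The integrand of the second has $H^\alpha$ norm $O(s^{\alpha-2}\mathcal N^{1/4})$. Together with (2.4), this gives

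$$
\begin{gathered}
\|K_t\|_{H^{4/5}}+\|U\|_{H^{1/4}}+\|\mathsf Y\|_{H^1}\lesssim\mathcal N^{1/2},\qquad\|K\|_4+\|U^\flat_t\|_4\lesssim\mathcal N^{1/4},\\
\|U-\mathsf Y\|_2\lesssim t_0^{-1/2}\mathcal N^{1/2}.
\end{gathered}\tag{3.13}
$$

Interpolating between $L^2$ and $L^4$, with weights $\frac34$ and $\frac14$, yields

$$
\|(1-\theta_t)K\|_{16/7}+t\|\dot\theta_tK\|_{16/7}\lesssim t^{-3/5}\mathcal N^{7/16},\qquad\|\tau_hK-K\|_{16/7}\lesssim|h|^{3/5}\mathcal N^{7/16}.\tag{3.14}
$$

Now (3.6) follows from (3.12), (3.13) and Lemma 2.1. The bound on $U-U_\square$ follows from (3.13) and (A.3). In regime (L), $U=\mathsf Y$ and $\rho-\tilde\rho=-q_{t_0}$, so (3.6) is immediate.

**Step 2 (Small scales, regime (C)).** We show that each $E_j$ equals a quantity independent of $u$ and $r$, plus $O(t^{-11/10}\mathcal N)$. Throughout, we split $U=X+K$. Note that $\|(1-\theta_t)K_t\|_2+t\|\dot\theta_tK\|_2\lesssim t^{-4/5}\mathcal N^{1/2}$.

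*Estimate of $E_1$.* The term containing $X$ twice does not depend on $u$. By Hölder's inequality with exponents $(4,4,2)$, the two mixed terms are $O(t^{-1/2-4/5}\mathcal N^{1/2})$. The last term is bounded by
$$\|B_t\|_{16}\,\|\dot\theta_tK\|_{16/7}\,\|(1-\theta_t)K_t\|_2\lesssim t^{-7/5}\mathcal N .$$

*Estimate of $E_2$.* The part containing $\dot\theta_tX$ equals $\frac12\langle U^\flat_t,\Xi^1_tU^\flat_t\rangle$. By (2.5) it is $O(t^{-9/8}\mathcal N)$. The other part is bounded by
$$C\|Z_t\|_{16}\,\|U^\flat_t\|_4^2\,\|\dot\theta_tK\|_{16/7}\lesssim t^{-11/10}\mathcal N .$$

*Estimate of $E_3$.* We have
$$-2E_3=\langle U^\flat_t,\Xi^2_tU^\flat_t\rangle+\sum_hw_t(h)\big\langle B_tU^\flat_t,(\tau_hB_t)(\tau_hU^\flat_t-U^\flat_t)\big\rangle .$$
The first term is $O(t^{-9/8}\mathcal N)$ by (2.5). The second is $O(t^{-5/4}\mathcal N)$, by Hölder's inequality with exponents $(8,4,8,2)$ and (A.3).

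*Estimate of $E_4$.* The part containing $\theta_tX$ does not depend on $u$. By (2.3), the rest equals
$$-\langle\Xi^4_t,\theta_tK\rangle+3\hat\gamma\sum_hw_t(h)G_t(h)^2\big\langle Z_t,(1-\tau_{-h})\theta_tK\big\rangle .$$
Interpolation in Lemma 2.2 gives $\|\Xi^4_t\|_{H^{-4/5}}\lesssim t^{-1/2-3/5}$, which controls the first term. The second is $O(t^{-1+1/2-4/5}\mathcal N^{1/2})$.

*Estimate of $E_5$.* We have $\langle Z_t,\dot\theta_tX\rangle=0$ by orthogonality of chaoses. The remaining terms are $O\big((t^{-13/10}+t^{-5/4})\log(2+t)\,\mathcal N\big)$.

Absorb the terms independent of $u$ into $\mathfrak c$. The integral in Lemma 2.3 then contributes $O(t_0^{-1/10}\mathcal N)$.

**Step 3 (Large scales).** We estimate $\Theta$, with $A$, $B$, $U^\flat$ evaluated at time $t_0$. By Lemma 2.1 and (2.3), its first and last terms are $O(t_0^{3/2}N^{-1/2}\mathcal N)$. Lemma 2.1 also gives

$$
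\tfrac12\langle U^\flat,BU^\flat\rangle+\langle\mathsf Z,\nabla V(U^\flat)\rangle=\lambda\|P\|_2^2+\lambda\langle P,|U^\flat|^2\rangle+O(t_0N^{-1/4}\mathcal N).
$$

Two discrepancies remain, and both vanish in regime (L).

For the first, $|\mathbf EB^2|\lesssim t_0^2/N$. So (2.5) with $j=3$ gives $\|BU^\flat\|_2^2\lesssim t_0^2(N^{-1}+t_0^{-1/8})\mathcal N$. Since $\|\mathsf Y-U^\flat\|_2\lesssim t_0^{-1}\mathcal N^{1/2}$,
$$|\langle BU^\flat,\mathsf Y-U^\flat\rangle|\lesssim(N^{-1/2}+t_0^{-1/16})\mathcal N .$$

For the second, (2.4) and (3.14) give
$$\big|\langle P,|U|^2-|U^\flat|^2\rangle\big|\lesssim\|\mathsf Z\|_{16}\|U\|_4^2\|U-U^\flat\|_{16/7}\lesssim(N^{-1/2}+t_0^{-1/10})\mathcal N .$$

Finally,
$$\lambda P^2+\lambda P|U|^2+V(U)=\tfrac\lambda4\rho^2-\tfrac{\lambda\kappa}4|U|_4^4 .$$
Since $t_0=N^{1/16}$, this proves (3.4).

**Step 4 (Large fields).** Uniformly in $R$,
$$g_R(x)\le R^{-3/8}|x|^{11/4},\qquad|g_R(x)-g_R(y)|\lesssim(|x|+|y|)|x-y| .$$
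In regime (L), (3.5) follows from Hölder's inequality with exponents $(16,4,16/11)$.

In regime (C), replacing $U$ by $K$ in $\langle P,g_R(U)\rangle$ costs $O(N^{-1/2}\mathcal N)$, by (2.4). We are left with $\langle\mathsf Z,F\rangle$, where $F=g_R(K)\,\theta_{t_0}K$. By (3.13) and (3.14),

$$
\|F\|_{16/15}\lesssim R^{-3/8}\mathcal N,\qquad\|\tau_hF-F\|_{16/15}\lesssim|h|^{3/5}\mathcal N .
$$

For $t>2$ the kernel of $\dot\theta_t$ has total mass zero. Hence $\|\dot\theta_tF\|_{16/15}\lesssim t^{-8/5}\mathcal N$. Also $\|\theta_t\mathsf Z\|_{16}\lesssim t^{1/2}$ by (A.2). With $s=3R^{1/2}$, we conclude that

$$
|\langle\mathsf Z,F\rangle|\le|\langle\theta_s\mathsf Z,F\rangle|+\int_s^\infty|\langle\theta_{2t}\mathsf Z,\dot\theta_tF\rangle|\,dt\lesssim\big(s^{1/2}R^{-3/8}+s^{-1/10}\big)\mathcal N .
$$

This proves (3.5). $\square$

## 4. Latent heat and coexistence of phases

The measure $\nu_{\Lambda,r}$ has a nearest-neighbour ferromagnetic coupling. It is therefore reflection positive across planes between sites, and we use two standard consequences.

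The chessboard estimate [FILS78, Bis09] states that, for any Borel $D\subset\mathbb R^N$ and any set $\mathcal B$ of blocks,

$$
\nu_{\Lambda,r}(\psi_\square\in D\text{ for all }\square\in\mathcal B)\le\nu_{\Lambda,r}(\mathcal A_{D,0})^{|\mathcal B|(\ell/L)^d}.\tag{4.1}
$$

Gaussian domination [FSS76] states that, for any $j:\Lambda\to\mathbb R^{d\times N}$,

$$
\nu_{\Lambda,r}\Big[\exp\Big(\varepsilon^d\sum_xj\cdot\nabla\psi\Big)\Big]\le\exp\Big(\frac{\varepsilon^d}{2N}\sum_x|j|^2\Big).\tag{4.2}
$$

Given $\delta$, which we may assume small, choose parameters in the following order.

1. Put $\delta_0=\min(\delta^2/12,v/8)$, and take $c_0$ from Lemma 1.3(3).
2. Choose $\beta\in(0,1)$ with $r_*\pm\beta\in I$. Require the difference quotients of $W^0$ and $W^1$ between $r_*$ and $r_*\pm\beta$ to be within $\delta/8$ of the derivatives at $r_*$.
3. Choose $\delta_1\le c_0$ much smaller than $\beta\delta$.
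4. Choose $\vartheta$ much smaller than $\delta_0$, $\delta_1$ and $|W^1-W^0|(r_*\pm\delta_1)$, and take $\ell$ from Theorem 3.1.

Below, $p_N$ denotes quantities that tend to zero as $N\to\infty$, uniformly in $\Lambda$ and in $|r-r_*|\le\delta_1$.

### 4.1. Block estimates

A block has *type* $\mathfrak m\in\mathcal M$ if $|\psi_\square-\mathfrak m|_\infty\le\delta_0$. It is *bad* if it has no type. Let $D^0$ be the set of vectors of type $0$, and let $D^1$ be the set of vectors of nonzero type.

**Lemma 4.1.** *For $|r-r_*|\le\delta_1$, any two blocks have a common type with probability at least $1-p_N$. There is $r_\Lambda$ with $|r_\Lambda-r_*|\le\delta_1$ and $\nu_{\Lambda,r_\Lambda}(\psi_\square\in D^0)=\frac12$.*

*Proof.* By Theorem 3.1 and Lemma 1.3(3), the probability that all blocks are bad is at most $e^{-c_0NL^d/2}$. By (4.1), any $n$ given blocks are all bad with probability at most $e^{-c_0N\ell^dn/2}$.

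Call a pair of adjacent blocks *steep* if their averages differ by at least $v/2$ in some component. The difference of the two averages has the form $\varepsilon^d\sum_xj\,\nabla_k\psi$, where $0\le j\le\ell^{1-d}$ and $j$ is supported on the two blocks. Choose a component and a sign for each pair, and apply (4.2) with Chebyshev's inequality. This shows that $n$ given pairs are all steep with probability at most $(2Ne^{-cN\ell^{d-2}})^n$.

Call a pair *defective* if it is steep or contains a bad block. Among $n$ defective pairs, at least half are steep or at least half contain a bad block. Each block lies in $2d$ pairs. So $n$ given pairs are all defective with probability at most $p_N^n$.

Now take blocks $\square,\square'$ in a common two-dimensional coordinate plane, which is a discrete torus of side $L/\ell$. Suppose that $\square$ has type $\mathfrak m$ and $\square'$ does not. Every pair joining a block of type $\mathfrak m$ to a block not of that type is defective.

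The corresponding dual edges form an even subgraph, and hence a union of edge-disjoint cycles. A fixed path from $\square$ to $\square'$ crosses one of these cycles an odd number of times. If that cycle has length $n<L/\ell$, it is contractible and surrounds $\square$ or $\square'$. There are at most $Cn^23^n$ such cycles. If $n\ge L/\ell$, the same count bounds the number of all cycles of length $n$.

Summing $Cn^23^np_N^n$ over $n\ge4$ proves the first claim for coplanar blocks. Two general blocks are joined by at most $d$ coplanar steps.

At $r=r_*+\delta_1$ we have $W^1>W^0$. Theorem 3.1, Lemma 1.3(2) and (4.1) then give $\nu_{\Lambda,r}(\psi_\square\in D^1)\le p_N$. Likewise $\nu_{\Lambda,r}(\psi_\square\in D^0)\le p_N$ at $r=r_*-\delta_1$. Since bad blocks have probability at most $p_N$, the intermediate value theorem provides $r_\Lambda$. $\square$

### 4.2. Latent heat

*Proof of Theorem 1.1.* Work at $r=r_\Lambda$, and let $n_{\mathfrak m}$ be the fraction of blocks of type $\mathfrak m$. By Lemma 4.1, the expectation of $\sum_{\mathfrak m}n_{\mathfrak m}^2$ is at least $1-p_N$. Hence $\max_{\mathfrak m}n_{\mathfrak m}\ge1-\sqrt{p_N}$ with probability at least $1-\sqrt{p_N}$.

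The expectation of $n_0$ is $\frac12$. For large $N$, each of the events $\mathcal A^j=\mathcal A_{D^j,\sqrt{p_N}}$, $j=0,1$, therefore has probability at least $\frac14$.

Put $\mathfrak f^j(r)=\mathfrak f_\Lambda(r|\mathcal A^j)$. For large $N$, Theorem 3.1 and Lemma 1.3 give

$$
\mathfrak f^j(r)\ge\mathfrak c+W^j(r)-2\vartheta\quad(r\in I),\qquad\mathfrak f^j(r_\Lambda)\le\mathfrak c+W^j(r_*)+C\delta_1+2\vartheta .
$$

By concavity, the slope $\varrho^j_\Lambda=(\mathfrak f^j)'(r_\Lambda)$ lies between the difference quotients of $\mathfrak f^j$ from $r_\Lambda$ to $r_*+\beta$ and to $r_*-\beta$. Our choice of parameters thus gives
$$|\varrho^j_\Lambda-(W^j)'(r_*)|\le\delta/4 .$$
Moreover, for all $r$,

$$
\mathfrak f_\Lambda(r)\le\mathfrak f^j(r)\le\mathfrak f_\Lambda(r_\Lambda)+\frac{\log4}{NL^d}+\varrho^j_\Lambda(r-r_\Lambda).\tag{4.3}
$$

By Theorem 3.1 with $D=\mathbb R^N$, the concave functions $\mathfrak f_\Lambda-\mathfrak f_\Lambda(r_*)$ are uniformly bounded on $I$. Pass to a subsequence along which they converge locally uniformly in the interior of $I$, and along which $r_\Lambda\to r_N$ and $\varrho^j_\Lambda\to\varrho^j$.

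By (4.3), both $\varrho^0$ and $\varrho^1$ are supergradients of the limit at $r_N$. They differ by at least $Q-\delta/2$. $\square$

### 4.3. Convergence of measures

*Proof of Theorem 1.2.* In regime (L), tightness follows from (3.3).

In regime (C), regard $\psi$ as constant on lattice cells. Let $\varphi\in L^2$ be supported in one block. By the discrete Poincaré inequality, $\psi_i(\varphi)$ equals $\psi_{\square,i}\int\varphi$ plus a term $\varepsilon^3\sum_xj\cdot\nabla\psi_i$ with $\|j\|_{L^2}\lesssim\|\varphi\|_{L^2}$. Hence (3.3) and (4.2) give

$$
\nu_{\Lambda,r_\Lambda}\big[\psi_i(\varphi)^2\big]\le C(\ell)\|\varphi\|_{L^2}^2.\tag{4.4}
$$

This implies tightness in $H^{-3}_{loc}$. It also allows any limit field to be tested against compactly supported $L^2$ functions, with convergence of the joint laws.

In both regimes, let $\nu$ be a limit along a further subsequence. It is invariant under signed permutations and under translations. In regime (C), invariance under dyadic translations extends to all translations by (4.4).

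By the mean ergodic theorem, the averages of $\psi_\square$ over growing cubes converge in $L^2(\nu)$ to a random vector $M$. A fixed translation changes such an average only through boundary blocks, so $M$ is translation invariant.

Lemma 4.1, (3.3) and Cauchy–Schwarz give, for all pairs of blocks and large $N$,
$$\nu\big[|\psi_\square-\psi_{\square'}|_\infty\big]\le2\delta_0+C(\ell)\sqrt{p_N}\le3\delta_0 .$$
Averaging over $\square'$ gives $\nu[|M-\psi_\square|_\infty]\le3\delta_0$. By Markov's inequality,
$$\nu(|M-\psi_\square|_\infty>\delta/2)\le6\delta_0/\delta\le\delta/2 .$$

The sets $D^0$ and $D^1$ are closed. Hence $\nu(\psi_\square\in D^0)\ge\frac12$ and $\nu(\psi_\square\in D^1)\ge\frac12-p_N$. The stated bounds follow, since the $2N$ nonzero types have equal probability by symmetry.

The events $\{|M-\mathfrak m|_\infty\le\delta\}$, $\mathfrak m\in\mathcal M$, are disjoint and translation invariant. The event for $\mathfrak m=0$ is also invariant under signed permutations.

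In regime (L), the specification is of nearest-neighbour type and is continuous in the boundary spins and in the bare mass. So $\nu$ satisfies the DLR equations at the limiting bare mass. Since $M$ is tail measurable, the conditioned measures satisfy them as well. $\square$

## Appendix A. Fourier multipliers

This appendix concerns regime (C). For $t\ge\frac12$, each of the operators $\theta_t$, $t\dot\theta_t$, $t^{3/2}J_t$ and $t^3J_t^2$ can be written as $\sum_{h\in\varepsilon\mathbb Z^3}w(h)\tau_h$ with

$$
\sum_h|w(h)|(1+t|h|)\lesssim1.\tag{A.1}
$$

Indeed, if $\varepsilon t$ is large, the operator is $0$ or the identity. Otherwise its symbol is a fixed smooth function of $\omega(k)^2/t^2$. It is periodic in $k$, is supported in $|k|\lesssim t$ within the Brillouin zone, and has derivatives of order $n$ bounded by $C_nt^{-n}$. Integration by parts gives $|w(h)|\lesssim(\varepsilon t)^3(1+t|h|)^{-10}$, which proves (A.1). In particular, these operators are uniformly bounded on every $L^p$.

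In the Brillouin zone, $\omega(k)\simeq1+|k|$. Hence $\#\{k:\omega(k)\le t\}\lesssim(Lt)^3$. Plancherel's identity and the Hausdorff–Young inequality then give

$$
|G_t(x)|\le G_t(0)\lesssim t,\qquad\varepsilon^3\sum_xG(x)^2\lesssim1,\qquad\varepsilon^3\sum_xG_t(x)^4\lesssim t.\tag{A.2}
$$

Plancherel's identity also gives

$$
\|\tau_hF-F\|_2\lesssim|h|^\alpha\|F\|_{H^\alpha}\qquad(0\le\alpha\le1).\tag{A.3}
$$

## Appendix B. The limiting potential

*Proof of Lemma 1.3.* The function $H$ is increasing and strictly concave, and $H'\to1$ at infinity. So $\sigma_r(y)$ is strictly convex in $y$, strictly increasing in $r$, and asymptotic to $\lambda y$.

By (1.2), $W_r'$ is strictly convex, positive at $y=0$, and asymptotic to $\lambda(1-\kappa)y/2$. Also $W_r(y)-W_r(0)$ is strictly increasing in $r$ for each $y>0$.

Since $H(\sigma)\le\sigma/\kappa+C$, we have $W_r'>0$ everywhere when $r$ is large.

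On the other hand, $W_r(y)<W_r(0)$ for some $y$ when $r$ is close to $r_0$. If $r_0$ is finite, this holds because $H^{-1}(r_0+\lambda y)/y\to\lambda\kappa_d<\lambda\kappa$ as $y\to0$. If $r_0=-\infty$, it holds because $\sigma_r\to0$ locally uniformly as $r\to-\infty$.

Let $r_*>r_0$ be the least $r$ for which $0$ minimizes $W_r$. As $r\uparrow r_*$, the minimizers of $W_r$ stay bounded. They also stay away from $0$, because $W_{r_*}'(0)>0$. So $W_{r_*}$ has a second minimizer $v^2>0$. It has no further minimizer, since $W_{r_*}'$ has at most two zeros.

Choose $I$ so small that $W_r\ge W_r(0)$ on $[0,v^2/2]$ and $|W^1-W^0|\le\min(1,\lambda\kappa v^4/32)$ for $r\in I$. The minimum defining $W^1(r_*)$ is attained only at $v^2$. Hence $W^1$ is differentiable at $r_*$, and (1.2) gives
$$Q=\frac{\sigma_{r_*}(v^2)-\sigma_{r_*}(0)}{2\lambda}>0 .$$
This proves (1).

For $y=|s|^2$ we have

$$
\mathcal W_r(s)\ge W_r(y)+\tfrac{\lambda\kappa}4\,y\,(y-|s|_\infty^2).\tag{B.1}
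$$

If $|s|_\infty\le v/2$, then either $y\le v^2/2$, or the last term is at least $\lambda\kappa v^4/32$. In both cases $\mathcal W_r(s)\ge W^0(r)$. If $|s|_\infty\ge v/2$, then $y\ge v^2/4$, so $\mathcal W_r(s)\ge W^1(r)$. This proves (2).

Finally, suppose that $|r-r_*|$ and $\mathcal W_r(s)-\min W_r$ are both small. By (B.1), $y$ is close to $0$ or to $v^2$. In the second case $|s|_\infty^2$ is also close to $y$. In both cases $s$ is close to $\mathcal M$, uniformly in $N$. This proves (3). $\square$

## References

[Aha73] A. Aharony. Critical behavior of anisotropic cubic systems. *Phys. Rev. B* 8 (1973), 4270.

[ASYZ97] P. Arnold, S. R. Sharpe, L. G. Yaffe, Y. Zhang. Weakly first-order phase transitions: the $\epsilon$ expansion vs. numerical simulations in the cubic anisotropy model. *Phys. Rev. Lett.* 78 (1997), 2062.

[BC03] M. Biskup, L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. *Comm. Math. Phys.* 238 (2003), 53–93.

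[BD98] M. Boué, P. Dupuis. A variational representation for certain functionals of Brownian motion. *Ann. Probab.* 26 (1998), 1641–1659.

[BG20] N. Barashkov, M. Gubinelli. A variational method for $\Phi^4_3$. *Duke Math. J.* 169 (2020), 3339–3415.

[Bis09] M. Biskup. Reflection positivity and phase transitions in lattice spin models. *Lecture Notes in Math.* 1970 (2009), 1–86.

[CGW22] A. Chandra, T. S. Gunaratnam, H. Weber. Phase transitions for $\phi^4_3$. *Comm. Math. Phys.* 392 (2022), 691–782.

[CW73] S. Coleman, E. Weinberg. Radiative corrections as the origin of spontaneous symmetry breaking. *Phys. Rev. D* 7 (1973), 1888.

[DS26] M. G. Delgadino, S. A. Smith. Mass generation for the two dimensional $O(N)$ linear sigma model in the large $N$ limit. arXiv:2601.19630.

[FILS78] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon. Phase transitions and reflection positivity I. *Comm. Math. Phys.* 62 (1978), 1–34.

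[FSS76] J. Fröhlich, B. Simon, T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* 50 (1976), 79–95.

[GJS75] J. Glimm, A. Jaffe, T. Spencer. Phase transitions for $\phi^4_2$ quantum fields. *Comm. Math. Phys.* 45 (1975), 203–216.

[HLM74] B. I. Halperin, T. C. Lubensky, S.-K. Ma. First-order phase transitions in superconductors and smectic-A liquid crystals. *Phys. Rev. Lett.* 32 (1974), 292.

[Imb81] J. Z. Imbrie. Phase diagrams and cluster expansions for low temperature $P(\phi)_2$ models I, II. *Comm. Math. Phys.* 82 (1981).

[KS82] R. Kotecký, S. B. Shlosman. First-order phase transitions in large entropy lattice models. *Comm. Math. Phys.* 83 (1982), 493–515.

[Leh13] J. Lehec. Representation formula for the entropy and functional inequalities. *Ann. Inst. Henri Poincaré Probab. Stat.* 49 (2013), 885–899.

[Rud78] J. Rudnick. First-order transition induced by cubic anisotropy. *Phys. Rev. B* 18 (1978), 1406.

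[SSZZ22] H. Shen, S. A. Smith, R. Zhu, X. Zhu. Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization. *Ann. Probab.* 50 (2022), 131–202.

[SZZ22] H. Shen, R. Zhu, X. Zhu. Large $N$ limit of the $O(N)$ linear sigma model in 3D. *Comm. Math. Phys.* 394 (2022), 953–1009.

[Üst14] A. S. Üstünel. Variational calculation of Laplace transforms via entropy on Wiener space and applications. *J. Funct. Anal.* 267 (2014), 3058–3083.

[vES02] A. C. D. van Enter, S. B. Shlosman. First-order transitions for $n$-vector models in two and more dimensions: rigorous proof. *Phys. Rev. Lett.* 89 (2002), 285702.

[Wal73] D. J. Wallace. Critical behaviour of anisotropic cubic systems. *J. Phys. C* 6 (1973), 1390.
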